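\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{procedure}[theorem]{Procedure}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\mim}{\operatorname{mim}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Merge}{\operatorname{Merge}}
\newcommand{\FVS}{\textsc{Feedback Vertex Set}}
\newcommand{\CFVS}{\textsc{Connected Feedback Vertex Set}}

\title{Feedback Vertex Set and Beyond Parameterized by Mim-width,\\ Without a Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many NP-hard problems can be solved in polynomial time when the input graph comes with a decomposition of bounded mim-width. We show that such a decomposition cannot be found unless $\mathrm P=\mathrm{NP}$, and that for a large class of problems it is not needed.

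Our first result is a deterministic algorithm that, given only a graph of mim-width at most $w$, finds a minimum-weight feedback vertex set in time $n^{O(w)}$. The best bound known with a decomposition has the same form. We then prove that for every constant $b$ it is NP-hard to distinguish linear mim-width at most $3$ from mim-width greater than $b$. Hence, unless $\mathrm P=\mathrm{NP}$, no XP algorithm approximates mim-width within any function of the optimum.

Finally, we solve every locally checkable vertex partitioning problem with connectivity, acyclicity and cardinality constraints in time $n^{O(w^2\log w)}$, again from the graph alone. This includes the weighted versions of \CFVS, \textsc{Independent Set} and \textsc{Dominating Set}.
\end{abstract}

\section{Introduction}

A feedback vertex set of a graph is a set of vertices whose removal leaves a forest. Finding a smallest one, with or without the requirement that it be connected, is a standard test of what dynamic programming over a graph decomposition can achieve. Bojikian and Kratsch~\cite{BK} recently solved \FVS{} in randomized time $O(6^kn^c)$ and \CFVS{} in randomized time $O(18^kn^c)$ on graphs of clique-width $k$. Like nearly all algorithms in this line of work, theirs receive the decomposition as part of the input. This paper is about that assumption.

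For treewidth and clique-width, the assumption only affects the dependence on the parameter, because an approximate decomposition can be computed first~\cite{OS}. The situation changes for \emph{mim-width}~\cite{Vat}, which measures a cut by the largest induced matching across it. Mim-width is at most clique-width. It is also bounded on many classes of unbounded clique-width, such as interval, permutation and $k$-trapezoid graphs~\cite{BV} and $H$-graphs~\cite{FGR}.

A rich algorithmic theory exists for the case that a decomposition of mim-width $w$ is given. Bui-Xuan, Telle and Vatshelle~\cite{BTV} solved the locally checkable vertex subset and partitioning problems in time $n^{O(w)}$ (see also~\cite{BV}). Jaffke, Kwon and Telle~\cite{JKT} obtained the same bound for \FVS, and showed that this problem is W[1]-hard for the parameter $w$. Bergougnoux and Kant\'e~\cite{BKa} added connectivity and acyclicity constraints, and Bergougnoux, Dreier and Jaffke~\cite{BDJ} unified these results in a logic.

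These algorithms apply to a class of graphs only if somebody can compute decompositions for it. S{\ae}ther and Vatshelle~\cite{SV} proved that computing mim-width is W[1]-hard. Bergougnoux, Bonnet and Duron~\cite{BBD} showed NP-hardness for a fixed width, which was later lowered to $2$~\cite{DLN}. None of this excludes an approximation, and any function of the optimum would be good enough. Two basic questions have therefore remained (see, e.g.,~\cite{BBD,DMNPR}). Can a decomposition of bounded width be computed in polynomial time on graphs of bounded mim-width? Failing that, are the above problems polynomial-time solvable on these graphs at all?

\paragraph{Our contribution.}
We answer the first question negatively, assuming $\mathrm P\ne\mathrm{NP}$, and the second positively. We begin with \FVS.

\begin{theorem}\label{thm:fvs}
There is a deterministic algorithm that, given an integer $w$ and a graph $G$ of mim-width at most $w$ with nonnegative integer vertex weights, computes a minimum-weight feedback vertex set of $G$ in time $n^{O(w)}$. No decomposition is part of the input.
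\end{theorem}

The algorithm does not construct a decomposition along the way. The next theorem shows that it cannot.

\begin{theorem}\label{thm:lb}
For every constant $b\ge3$, it is NP-hard to distinguish graphs of linear mim-width at most $3$ from graphs of mim-width greater than $b$. Hence, unless $\mathrm P=\mathrm{NP}$, there are no functions $f,g$ such that a decomposition of width at most $g(w)$ can be computed in time $n^{f(w)}$ for all graphs of mim-width at most $w$.
\end{theorem}

The lower bounds in~\cite{BK} rest on the Strong Exponential-Time Hypothesis, which has since been refuted (see~\cite{MIT} for an account). Theorem~\ref{thm:lb} only needs $\mathrm P\ne\mathrm{NP}$.

Our most general result concerns \emph{local problems} (Definition~\ref{def:local}). These ask for a cheapest coloring of the vertices with a fixed number of colors. The cost of a vertex depends on its color and on the number of its neighbors of each color, counted up to a fixed threshold. Unions of color classes may be required to be connected or acyclic, and the sizes of the classes may be prescribed.

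\begin{theorem}\label{thm:local}
For every local problem there is a deterministic algorithm that, given an integer $w\ge2$ and an instance whose graph has mim-width at most $w$, computes an optimal solution, if a feasible one exists, in time $n^{O(w^2\log w)}$. No decomposition is part of the input.
\end{theorem}

This covers the vertex-weighted versions of \textsc{Independent Set}, \textsc{Dominating Set} and all $(\sigma,\rho)$-problems with finite or cofinite $\sigma$ and $\rho$. It also covers \textsc{List $q$-Coloring}, \textsc{Longest Induced Path}, vertex-weighted \textsc{Steiner Tree}, and the connected variants of \FVS, \textsc{Vertex Cover}, \textsc{Dominating Set} and \textsc{Odd Cycle Transversal}. All of them are thus polynomial-time solvable on every class of bounded mim-width. For example, this holds for $H$-graphs with fixed $H$ when no representation is supplied. To the best of our knowledge, such a statement was not known even for \textsc{Independent Set}.

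Both algorithms output only feasible solutions, whatever the graph. The bound on the mim-width is used for optimality, which they do not certify. For bounded clique-width they are slower than the known algorithms; the gain lies in the much larger range of graphs.

\paragraph{Organization.}
Section~\ref{sec:overview} explains the ideas and their origins, and Section~\ref{sec:prelim} fixes notation. Theorems~\ref{thm:fvs}, \ref{thm:lb} and~\ref{thm:local} are proved in Sections~\ref{sec:fvs}, \ref{sec:lb} and~\ref{sec:local}, respectively. Section~\ref{sec:conclusion} lists open questions.

\section{Technique overview}\label{sec:overview}

\subsection{Upper bounds}

The decomposition appears only in the analysis. Each algorithm keeps a pool of candidates and recombines them under polynomially many guesses, which we call \emph{keys}. We perturb the weights so that the optimum $X^*$ is unique. We then show that after $h$ rounds the pool contains the part of $X^*$ below every node of height $h$ of the unknown tree.

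\textsc{Independent Set} illustrates the mechanism. Consider a cut $(A,\overline A)$ of the tree. At most $2w$ vertices of $X^*$ account for all neighbors that $X^*$ has across this cut. Guess them and delete their neighbors. No remaining vertex is adjacent to a vertex of $X^*$ on the other side, so $X^*$ can exchange its part in $A$ with any other remaining independent set. Now take two candidates and compute the heaviest independent set in their union, which induces a bipartite graph. If one candidate agrees with $X^*$ on $A$, then the exchange shows that the result does too, although the algorithm never learns $A$. For \FVS{} we first make acyclicity a local condition by attaching ranks to the vertices.

\paragraph{Connected feedback vertex set and local problems.}
For problems such as \textsc{Dominating Set} this is not enough, since a candidate may rely on a vertex across the cut that $X^*$ does not contain. We need to forbid such vertices without forbidding any vertex of $X^*$. Our separation lemma (Lemma~\ref{lem:sep}) achieves this. For every set $X$ and every cut of the tree it yields a small set $S\subseteq X$ and a set $F$, disjoint from $X$, that has a short description. For each edge $uv$ across the cut, either $u$ lies in $F$ or $v$ is already dominated by $S$. Once $S$ and $F$ are guessed, the instance falls into \emph{blocks} that the algorithm can compute and that do not cross the cut. Connectivity and acyclicity are then recorded by partitions of a few guessed vertices.

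\paragraph{Origins of the ideas.}
Dynamic programming over a polynomial family of pieces, in place of a single decomposition, goes back to Bouchitt\'e and Todinca~\cite{BT}. The closest relatives of our scheme are the container method of Abrishami et al.~\cite{ACPRT} and the carvers of Chudnovsky et al.~\cite{CMPPR}. These methods also improve a table towards a canonical optimum, using approximate separators that depend on the solution. Optimal recombination of two independent sets is known from genetic algorithms~\cite{AOT}. The separation lemma combines duality with VC-dimension, as Bousquet, Lagoutte and Thomass\'e~\cite{BLT} did to separate cliques from stable sets.

\subsection{Lower bound}

If several gadgets are completely joined to one another, then a large induced matching must stay inside one of them. Edges of this kind are also used in~\cite{BBD}. They let us make the value of a cut the \emph{maximum}, over many matchings on a common set of points, of the number of crossing edges. We arrange the points in paths that one cut must sever simultaneously. The places where the paths are severed select an option for each of them, and the matchings detect cliques of conflicting options. The gap comes from a recursive construction in the spirit of Kasperski and Zieli\'nski's bounds for min-max problems~\cite{KZ}.

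\section{Preliminaries}\label{sec:prelim}

Graphs are simple and undirected. The input graph is $G=(V,E)$ with $n=|V|\ge2$. We write $[k]=\{1,\dots,k\}$ and $\overline A=V\setminus A$. The set of neighbors of $v$ is $N(v)$, and $N(Z)=\bigcup_{v\in Z}N(v)$. Running times omit a factor polynomial in the bit length of the weights.

\paragraph{Mim-width.}
An edge \emph{crosses} $A\subseteq V$ if exactly one of its ends is in $A$. Let $\mim(A)$ be the largest $m$ for which there are $u_1,\dots,u_m\in A$ and $v_1,\dots,v_m\in\overline A$ such that $u_iv_j\in E$ if and only if $i=j$. We call these edges an \emph{induced matching across $A$}. Edges within either side play no role, and $\mim(A)=\mim(\overline A)$.

A \emph{decomposition} is a rooted binary tree whose leaves are the vertices of $G$. For a node $t$, let $V_t$ be the set of leaves below it. Leaves have height $0$. The \emph{width} of the decomposition is $\max_t\mim(V_t)$, and the \emph{mim-width} of $G$ is the minimum width. The \emph{linear mim-width} is the minimum, over all orderings of $V$, of the largest value $\mim(A)$ of a prefix $A$. It is at least the mim-width. We assume $w\ge2$ throughout.

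We use three standard facts. The first is from~\cite{BV}.

\begin{lemma}\label{lem:rep}
If $Z\subseteq A$, then some $R\subseteq Z$ with $|R|\le\mim(A)$ satisfies $N(R)\setminus A=N(Z)\setminus A$.
\end{lemma}
\begin{proof}
Take an inclusion-minimal such set $R$. Each of its vertices has a private neighbor in $\overline A$, and these edges form an induced matching across $A$.
\end{proof}

\begin{lemma}\label{lem:bal}
For every decomposition and every $Z\subseteq V$ with $|Z|\ge2$, there is a node $t$ such that both $V_t$ and $\overline{V_t}$ contain at least $|Z|/3$ vertices of $Z$.
\end{lemma}
\begin{proof}
Walk down from the root, always to a child with the most vertices of $Z$. Stop at the first node that has at most $2|Z|/3$ of them.
\end{proof}

\begin{lemma}\label{lem:forest}
If $S$ is a set of vertices of a forest, then at most $|S|$ vertices outside $S$ have two or more neighbors in $S$.
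\end{lemma}
\begin{proof}
Any $m$ such vertices span at least $2m$ edges together with $S$, so $2m\le m+|S|$.
\end{proof}

\section{Upper bound for Feedback Vertex Set}\label{sec:fvs}

Let $\omega\colon V\to\mathbb N$ be the weights. We compute an induced forest of maximum weight and return its complement.

\subsection{Ranked forests}

Let $\Omega=V\times[n]$. An \emph{element} $(v,r)\in\Omega$ stands for the vertex $v$ with rank $r$. For $X\subseteq\Omega$ and $A\subseteq V$, let $X[A]$ be the set of elements of $X$ whose vertex is in $A$.

\begin{definition}
Two elements $(u,r')$ and $(v,r)$ are \emph{in contact} if $u=v$ or $uv\in E$. The element $(u,r')$ is \emph{below} $(v,r)$ if $uv\in E$ and $r'\le r$. A \emph{ranked forest} is a set $X\subseteq\Omega$ that uses each vertex at most once, and in which every element has at most one element of $X$ below it.
\end{definition}

The vertex sets of ranked forests are exactly the sets that induce forests. Indeed, a forest can be ranked by depth, and a vertex of maximum rank on a cycle would have two neighbors below it. Every subset of a ranked forest is a ranked forest.

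Number the elements from $0$ to $n^2-1$. If the $i$th element is $(v,r)$, give it the weight $2^{n^2}\omega(v)+2^i$. Distinct subsets of $\Omega$ now have distinct weights. Let $X^*$ be the heaviest ranked forest. Its vertices form an induced forest of maximum weight.

\subsection{Keys}

\begin{definition}
A \emph{key} is a triple $\kappa=(S,K,\pi)$, where $K$ is a ranked forest with $|K|\le16w$, $S\subseteq K$, and $\pi\colon K\to\Omega\cup\{\bot\}$. We require that every element of $K$ below an element $p\in K$ equals $\pi(p)$.

The set $L_\kappa$ of \emph{allowed} elements consists of all $a=(v,r)$ such that
\begin{itemize}
\item $v$ is not used by $K$,
\item $v$ is adjacent to at most one vertex used by $S$, and
\item if $a$ is below some $p\in K$, then $a=\pi(p)$.
\end{itemize}
A \emph{$\kappa$-set} is a set $Y\subseteq L_\kappa$ such that $K\cup Y$ is a ranked forest.
\end{definition}

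Within $K\cup L_\kappa$, only $\pi(p)$ can be below an element $p\in K$. So the condition on ranked forests never fails at $K$.

\begin{lemma}\label{lem:union}
Subsets of $\kappa$-sets are $\kappa$-sets. If $Y_1$ and $Y_2$ are $\kappa$-sets and no element of $Y_1$ is in contact with an element of $Y_2$, then $Y_1\cup Y_2$ is a $\kappa$-set.
\end{lemma}
\begin{proof}
The first claim is clear. In $K\cup Y_1\cup Y_2$ no vertex is used twice, and everything below an element of $Y_i$ lies in $K\cup Y_i$.
\end{proof}

\begin{definition}
A key $\kappa=(S,K,\pi)$ \emph{fits} a set $A\subseteq V$ if $K\subseteq X^*$, the set $Y^*=X^*\setminus K$ is contained in $L_\kappa$, and no element of $L_\kappa$ is in contact with an element of $Y^*$ on the other side of $(A,\overline A)$.
\end{definition}

\begin{lemma}\label{lem:fit}
If $\mim(A_1),\mim(A_2)\le w$, then some key fits both $A_1$ and $A_2$.
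\end{lemma}
\begin{proof}
For each $A\in\{A_1,\overline{A_1},A_2,\overline{A_2}\}$, let $Z_A$ be the set of vertices of $X^*[A]$. Apply Lemma~\ref{lem:rep} to $Z_A$ to get $R_A$, and then to $Z_A\setminus R_A$ to get $R'_A$. Let $S$ be the set of elements of $X^*$ whose vertex lies in one of these eight sets, so $|S|\le8w$.

Obtain $K$ from $S$ by adding every element of $X^*$ whose vertex has two or more neighbors among the vertices of $S$. By Lemma~\ref{lem:forest}, $|K|\le16w$. Let $\pi(p)$ be the element of $X^*$ below $p$, or $\bot$ if there is none. Then $\kappa=(S,K,\pi)$ is a key and $X^*\setminus K\subseteq L_\kappa$.

Let $A$ be one of the four sets, and suppose that $v\notin A$ is adjacent to a vertex of $(X^*\setminus K)[A]$. That vertex lies in $Z_A\setminus(R_A\cup R'_A)$. Hence $v$ has a neighbor in $R_A$ and another one in $R'_A$, and no element with vertex $v$ is allowed.
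\end{proof}

\subsection{Algorithm}

\begin{procedure}
The operation $\Merge_\kappa(Y,X)$ takes a $\kappa$-set $Y$ and a ranked forest $X$. Let $Z_0=X\cap L_\kappa$. Let $Z$ consist of the elements of $Z_0$ that have at most one element of $K\cup Z_0$ below them. The operation returns the heaviest set $Y'\cup Z'$ such that $Y'\subseteq Y$, $Z'\subseteq Z$, and no element of $Y'$ is in contact with an element of $Z'$.
\end{procedure}

By construction $Z$ is a $\kappa$-set, so the output is a $\kappa$-set by Lemma~\ref{lem:union}. The output is a maximum-weight independent set in the bipartite contact graph between a copy of $Y$ and a copy of $Z$. It can therefore be found in polynomial time by a minimum cut computation.

\begin{lemma}\label{lem:merge}
Suppose that $\kappa$ fits $A$, and that $Y[A]=Y^*[A]$ or $X[A]=X^*[A]$. Then $\widehat Y=\Merge_\kappa(Y,X)$ satisfies $\widehat Y[A]=Y^*[A]$.
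\end{lemma}
\begin{proof}
We first show that $Y^*[A]$ is contained in $Y$ or in $Z$. This is clear in the first case. In the second case, every $a\in Y^*[A]$ lies in $Z_0$. Since $\kappa$ fits $A$, all elements of $Z_0$ below $a$ lie in $X[A]\subseteq X^*$. As $K\subseteq X^*$ too, at most one element of $K\cup Z_0$ is below $a$. Thus $a\in Z$.

No element of $Y^*[A]$ is in contact with one of $\widehat Y[\overline A]$. Hence $Y^*[A]\cup\widehat Y[\overline A]$ is among the sets over which the operation maximizes. It follows that $\widehat Y[A]$ is at least as heavy as $Y^*[A]$.

Likewise, no element of $\widehat Y[A]$ is in contact with one of $Y^*[\overline A]$. By Lemma~\ref{lem:union}, $K\cup\widehat Y[A]\cup Y^*[\overline A]$ is a ranked forest. It is at least as heavy as $X^*$, so it equals $X^*$.
\end{proof}

\begin{algorithm}\label{alg:fvs}
Start with the pool that consists of the empty set and all one-element subsets of $\Omega$. Perform $n$ rounds. In each round, do the following for every key $\kappa=(S,K,\pi)$:
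\begin{enumerate}
\item Set $Y=\emptyset$.
\item For every $X$ that was in the pool when the round began, replace $Y$ by $\Merge_\kappa(Y,X)$.
\item Add $K\cup Y$ to the pool.
\end{enumerate}
Finally, return the heaviest member of the pool.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:fvs}]
All members of the pool are ranked forests. Fix a decomposition of width at most $w$. We claim that after $h$ rounds, for every node $t$ of height at most $h$, the pool contains a set $X$ with $X[V_t]=X^*[V_t]$. The initial pool satisfies this for the leaves.

Let $t$ have height $h\ge1$ and children $t_1,t_2$. By induction, at the start of round $h$ the pool contains sets $X_1,X_2$ with $X_i[V_{t_i}]=X^*[V_{t_i}]$. By Lemma~\ref{lem:fit}, some key fits both $V_{t_1}$ and $V_{t_2}$. Consider the iteration for this key. By Lemma~\ref{lem:merge}, merging with $X_i$ makes $Y$ agree with $Y^*$ on $V_{t_i}$, and all later merges preserve this. At the end, $K\cup Y$ agrees with $X^*$ on $V_t$. This proves the claim. Applied to the root, it shows that $X^*$ enters the pool.

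There are $n^{O(w)}$ keys, and each round adds one set per key. So the algorithm performs $n^{O(w)}$ merges.
\end{proof}

\section{Lower bound}\label{sec:lb}

We prove Theorem~\ref{thm:lb} by a reduction from $3$-SAT with exactly three literals per clause.

\subsection{Selection instances}

A \emph{selection instance} consists of disjoint \emph{groups} of \emph{options} and a symmetric \emph{conflict} relation between options of different groups. A \emph{selection} picks one option from each group. A \emph{clique} is a set of pairwise conflicting options.

\begin{lemma}\label{lem:gap}
For every fixed $t\ge1$, a formula $\varphi$ can be transformed in polynomial time into a selection instance $I_t$ with groups of size $3^t$ such that the following holds. If $\varphi$ is satisfiable, then some selection has no conflict. Otherwise, every selection contains a clique of size $2^t$.
\end{lemma}
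\begin{proof}
We may assume that no clause contains complementary literals. In $I_1$ the groups are the clauses, the options are the literal occurrences, and complementary occurrences conflict. Both properties are immediate.

The instance $I_{t+1}$ has a group for each tuple $(C,g_1,g_2,g_3)$, where $C$ is a clause and $g_1,g_2,g_3$ are groups of $I_t$. This group has an option $(i,o)$ for each $i\in[3]$ and $o\in g_i$. The \emph{occurrence} of this option is the $i$th literal occurrence of $C$. Options $(i,o)$ and $(i',o')$ of different groups conflict in two cases: if their occurrences are complementary, or if they have the same occurrence and $o$ conflicts with $o'$ in $I_t$. For fixed $t$ the size is polynomial.

Suppose that $\varphi$ is satisfiable. Fix a satisfying assignment and a conflict-free selection of $I_t$. In the group $(C,g_1,g_2,g_3)$, pick $(i,o)$, where the $i$th literal of $C$ is true and $o$ is the option selected in $g_i$. No conflict arises.

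Suppose that $\varphi$ is unsatisfiable. Fix a selection of $I_{t+1}$ and a clause $C$. We claim that there is $i\in[3]$ with the following property: for every group $g$ of $I_t$, some group $(C,g_1,g_2,g_3)$ with $g_i=g$ selects an option of the form $(i,o)$. Otherwise, choose a counterexample $g_i$ for each $i$. The resulting group $(C,g_1,g_2,g_3)$ could not select any option, which proves the claim.

Taking one such option $(i,o)$ for every $g$ defines a selection of $I_t$. By induction it contains a clique of size $2^t$. So our selection of $I_{t+1}$ contains a clique $Q_C$ of size $2^t$ whose options all have the same occurrence $\ell_C$ in $C$. Since $\varphi$ is unsatisfiable, two occurrences $\ell_C$ and $\ell_{C'}$ are complementary. Then $Q_C\cup Q_{C'}$ is a clique of size $2^{t+1}$.
\end{proof}

\subsection{Construction of the graph}

Fix $t$ with $2^t>3b$, and let $z=3^t$ and $L=9b+3$. Number the options in each group of $I_t$ from $1$ to $z$.

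\paragraph{Points.}
We take $L$ points $a_1,\dots,a_L$, called \emph{anchors}. For each group $g$ we take a path on new points $p_{g,0},p_{g,1},\dots,p_{g,zL}$. Its edge $p_{g,i-1}p_{g,i}$ is \emph{labeled} with the option of $g$ whose number is congruent to $i$ modulo $z$.

\paragraph{Matchings.}
We define a family $\mathcal M$ of matchings on the points.
\begin{itemize}
\item For each group $g$, the matching $M_g$ consists of the pairs $a_jp_{g,(j-1)z}$ for $j\in[L]$.
\item For each clique $Q$ of size $2^t$, the matching $M_Q$ consists of all path edges labeled with an option of $Q$.
\end{itemize}
The second set is a matching because $Q$ has at most one option per group and consecutive edges of a path have different labels.

\paragraph{The graph $G$.}
For each point $x$, the graph has a \emph{center} $c_x$ and a \emph{port} $(x,M)$ for every $M\in\mathcal M$. Its edges are as follows.
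\begin{itemize}
\item The center $c_x$ is adjacent to all ports $(x,M)$ and to nothing else.
\item Ports $(x,M)$ and $(y,M)$ are adjacent if and only if $xy\in M$.
\item Ports $(x,M)$ and $(y,M')$ with $M\ne M'$ are always adjacent.
\end{itemize}
Since $b$ is a constant, $G$ can be built in polynomial time.

\subsection{Proof of correctness}

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then $G$ has linear mim-width at most $3$.
\end{lemma}
\begin{proof}
Fix a conflict-free selection, and let $o_g\in[z]$ be the number selected in group $g$. We first order the points. In phase $j=1,\dots,L$, list $a_j$. Then, for one group $g$ after the other, continue listing its path up to and including $p_{g,(j-1)z+o_g-1}$. After phase $L$, list the remaining points path by path.

Consider a prefix of this order. Both ends of $a_jp_{g,(j-1)z}$ are listed in phase $j$, so at most one edge of $M_g$ crosses the prefix. Each path has at most one crossing edge. Except on the path that is currently being listed, this edge is labeled with the selected option. A clique contains at most one selected option, so at most two edges of $M_Q$ cross the prefix.

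Now order $V(G)$ by replacing every point with its center followed by its ports. Consider an induced matching across a prefix $A$. At most one center is incident with crossing edges, so at most one edge of the induced matching contains a center.

Suppose that it has three further edges $u_1v_1,u_2v_2,u_3v_3$, where $u_i\in A$. For $i\ne j$ the ports $u_i$ and $v_j$ are nonadjacent, so they belong to the same member of $\mathcal M$. These six conditions force all six ports to belong to one $M\in\mathcal M$. Then three edges of $M$ cross the set $\{x:(x,M)\in A\}$. This set is a prefix of the order of the points, a contradiction. Thus $\mim(A)\le3$.
\end{proof}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, then $G$ has mim-width greater than $b$.
\end{lemma}
\begin{proof}
Suppose that some decomposition has width at most $b$. By Lemma~\ref{lem:bal}, there is a set $A$ with $\mim(A)\le b$ such that both $A$ and $\overline A$ contain the centers of at least $L/3>3b$ anchors. Let $B=\{x:c_x\in A\}$.

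We claim that more than $3b$ edges of some $M\in\mathcal M$ cross $B$. If the path of some group $g$ lies entirely inside or entirely outside $B$, then $M_g$ has this property. Otherwise, choose a crossing edge on every path. The labels of these edges form a selection, which contains a clique $Q$ of size $2^t>3b$. Then $M_Q$ has this property.

Call a point \emph{split} if one of its ports is not on the same side as its center. For each split point with center in $A$, choose an edge from the center to a port in $\overline A$. These edges form an induced matching across $A$, so there are at most $b$ such points. By symmetry, at most $2b$ points are split in total.

Since $M$ is a matching, more than $b$ of its edges $xy$ cross $B$ and have no split end. The corresponding edges $(x,M)(y,M)$ form an induced matching across $A$. This contradicts $\mim(A)\le b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
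The first statement follows from Lemmas~\ref{lem:yes} and~\ref{lem:no}. For the second, let $b=\max\{3,g(3)\}$ and run the supposed algorithm with $w=3$ for $n^{f(3)}$ steps. Accept if it outputs a decomposition of width at most $b$, which can be checked in time $n^{O(b)}$. This distinguishes the two cases in polynomial time.
\end{proof}

\section{Connected Feedback Vertex Set and local problems}\label{sec:local}

\begin{definition}\label{def:local}
A \emph{local problem} is specified by constants $q\ge1$ and $d\ge2$ and two families $\mathcal C,\mathcal A$ of subsets of $[q]$. The \emph{view} of a vertex $v$ under a coloring $c\colon V\to[q]$ consists of $c(v)$ and the numbers $\min\{d,|N(v)\cap c^{-1}(j)|\}$ for $j\in[q]$.

An instance consists of a graph $G$, a set $\Sigma\subseteq\{0,\dots,n\}^q$, and, for each vertex, a cost in $\mathbb Z\cup\{\infty\}$ for each possible view. The cost of $c$ is the sum of the costs of the views of all vertices. The coloring $c$ is \emph{feasible} if
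\begin{itemize}
\item its cost is finite and $(|c^{-1}(j)|)_{j\in[q]}\in\Sigma$,
\item $G[c^{-1}(J)]$ is connected or empty for every $J\in\mathcal C$, and
\item $G[c^{-1}(J)]$ is a forest for every $J\in\mathcal A$.
\end{itemize}
The task is to find a feasible coloring of minimum cost.
\end{definition}

For example, \CFVS{} has $q=2$, $\mathcal C=\{\{1\}\}$ and $\mathcal A=\{\{2\}\}$, and a vertex costs its weight if it has color $1$. For \textsc{Dominating Set}, a vertex of color $2$ without a neighbor of color $1$ has infinite cost.

Multiply all costs by $q^n$, and add $(j-1)q^{i-1}$ when the $i$th vertex has color $j$. An optimum for the new costs is optimal for the old ones, and it is unique. Assume that a feasible coloring exists, and let $c^*$ be this optimum. The graph $G$ has mim-width at most $w$ throughout the section, and constants may depend on $q$ and $d$.

\subsection{The separation lemma}

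A set $Z\subseteq V$ is \emph{shattered} if each of its subsets has the form $N(y)\cap Z$ for some $y\in V$. The largest size of a shattered set is the VC-dimension of the neighborhoods of $G$.

\begin{lemma}\label{lem:vc}
The neighborhoods of $G$ have VC-dimension at most $3w$.
\end{lemma}
\begin{proof}
Let $Z$ be shattered, with $|Z|\ge2$. By Lemma~\ref{lem:bal}, there is $A$ with $\mim(A)\le w$ such that both sides contain at least $|Z|/3$ vertices of $Z$. For $u\in Z\cap A$ and $v\in Z\setminus A$, choose $y_{uv}$ with $N(y_{uv})\cap Z=\{u,v\}$.

If for every $u$ there is a $v$ with $y_{uv}\notin A$, then one such edge $uy_{uv}$ for each $u$ gives an induced matching across $A$ of size $|Z\cap A|$. Otherwise, there is $u$ with $y_{uv}\in A$ for all $v$, and the edges $y_{uv}v$ give one of size $|Z\setminus A|$. In both cases $|Z|/3\le w$.
\end{proof}

We use the following two published results. For a nonempty multiset $T$, let $\mu_T$ be the uniform distribution on $T$.

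\begin{lemma}[\cite{LLS}; see also \cite{HS}]\label{lem:sample}
Let $\mathcal R$ be a set system of VC-dimension at most $\Delta\ge1$ on a finite set, let $\nu$ be a probability distribution on that set, and let $0<\varepsilon\le1/2$. There is a multiset $T$ of $O((\Delta/\varepsilon)\log(1/\varepsilon))$ points from the support of $\nu$ such that $|\mu_T(R)-\nu(R)|\le\frac12\max\{\nu(R),\varepsilon\}$ for all $R\in\mathcal R$.
\end{lemma}

\begin{lemma}[\cite{MS}]\label{lem:ms}
In a graph with independence number at most $a$, two vertices drawn independently from the same distribution are equal or adjacent with probability at least $1/a$.
\end{lemma}

Fix $\varepsilon=1/(16w)$. Let $s=O(w^2\log w)$ be the size bound of Lemma~\ref{lem:sample} for this $\varepsilon$ and $\Delta=3w$. For a nonempty multiset $T$ of at most $s$ vertices, define the \emph{threshold set}
\[
F(T)=\{u\in V:\mu_T(N(u))\ge2\varepsilon\},
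\]
and let $F(\emptyset)=\emptyset$. There are $n^{O(s)}$ threshold sets.

\begin{lemma}[Separation lemma]\label{lem:sep}
Let $\mim(A)\le w$ and $X\subseteq V$. There are a set $S\subseteq X$ with $|S|\le s$ and a threshold set $F$ with $F\cap X=\emptyset$ such that the following holds. For every ordered pair $(v,u)$ of adjacent vertices on different sides of $(A,\overline A)$, we have $v\in N(S)$ or $u\in F$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the set of these ordered pairs. We may assume that it is nonempty. Say that $(v,u)$ and $(v',u')$ \emph{touch} if $v'u\in E$ or $vu'\in E$. Every pair touches itself.

Among pairs of which no two touch, those with $v\in A$ form an induced matching across $A$, and so do those with $v\notin A$. Hence there are at most $2w$ of them. By Lemma~\ref{lem:ms}, two pairs $(v,u)$ and $(v',u')$ drawn independently from any distribution on $\mathcal E$ touch with probability at least $1/(2w)$. By symmetry,
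\begin{equation}\label{eq:touch}
\Pr[v'\in N(u)]\ge\frac1{4w}=4\varepsilon.
\end{equation}

Let $\mathcal N$ be the polytope of all distributions $\nu$ on $V$ with $\nu(N(x))\le\varepsilon$ for every $x\in X$. Consider the following finite zero-sum game. The minimizer chooses $(v,u)\in\mathcal E$. The maximizer has two kinds of moves:
\begin{itemize}
\item a vertex $x\in X$, with payoff $1/\varepsilon$ if $v\in N(x)$ and $0$ otherwise;
\item an extreme point $\nu$ of $\mathcal N$, with payoff $\nu(N(u))/(4\varepsilon)$.
\end{itemize}
Take any mixed strategy of the minimizer, and let $\nu_0$ be the resulting distribution of $v$. If $\nu_0\notin\mathcal N$, then some $x\in X$ has expected payoff greater than $1$. If $\nu_0\in\mathcal N$, then $\nu_0$ is a mixture of extreme points, and by~\eqref{eq:touch} this mixture has expected payoff at least $1$. So the value of the game is at least $1$.

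By the minimax theorem, the maximizer has a mixed strategy with expected payoff at least $1$ against every pair. It is a convex combination of a distribution $\xi$ on $X$ and a point $\nu\in\mathcal N$. Therefore, every $(v,u)\in\mathcal E$ satisfies
\[
\xi(N(v))\ge\varepsilon\qquad\text{or}\qquad\nu(N(u))\ge4\varepsilon.
\]
If $\xi$ or $\nu$ has coefficient zero, then the other alternative holds for all pairs, and we take the corresponding sample below to be empty.

Apply Lemma~\ref{lem:sample} to the neighborhoods of $G$, using Lemma~\ref{lem:vc}. Let $S$ be the set underlying the sample for $\xi$, let $T$ be the sample for $\nu$, and let $F=F(T)$. If $\xi(N(v))\ge\varepsilon$, then $S$ meets $N(v)$. If $\nu(N(u))\ge4\varepsilon$, then $\mu_T(N(u))\ge2\varepsilon$, so $u\in F$. Finally, every $x\in X$ has $\nu(N(x))\le\varepsilon$. Hence $\mu_T(N(x))\le3\varepsilon/2$ and $x\notin F$.
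\end{proof}

\subsection{Frames and blocks}

\begin{definition}
A \emph{frame} consists of a set $P\subseteq V$ of \emph{pins}, a color for each pin, and sets $F_1,\dots,F_q\subseteq V$. A coloring of a subset of $V$ \emph{obeys} the frame if it gives pins their colors and gives color $j$ to no vertex of $F_j\setminus P$.

A vertex is \emph{$j$-saturated} if it is adjacent to at least $d$ pins of color $j$. A vertex $v$ \emph{depends on} a neighbor $u\notin P$ if there is a color $j$ such that $u\notin F_j$ and $v$ is not $j$-saturated. The \emph{blocks} are the connected components of the graph on $V$ in which two vertices are adjacent when one depends on the other. The frame \emph{separates} $A$ if $A$ is a union of blocks.
\end{definition}

The definition has the following consequence, which we use repeatedly.
\begin{quote}
$(\ast)$ Let $c$ obey the frame, and let $u\notin P$ be a colored neighbor of $v$ in another block. Then $v$ is $c(u)$-saturated.
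\end{quote}
So, for colorings of $V$ that obey the frame, the view of $v$ is determined by the pins and by the colors in the block of $v$. For a coloring $c$ of a union $U$ of blocks that obeys the frame, we can thus define $\cost(c)$ as the sum of the costs of the vertices of $U$. This quantity is additive over blocks.

The \emph{union} of frames obeyed by $c^*$ is formed by uniting their pins and, for each $j$, their sets $F_j$. It is again obeyed by $c^*$. Every dependence in the union is present in each of the original frames, so its blocks refine theirs.

\begin{lemma}\label{lem:frame}
If $\mim(A)\le w$, then $c^*$ obeys a frame that separates $A$, has at most $qds$ pins, and in which every $F_j$ is a union of $d$ threshold sets.
\end{lemma}
\begin{proof}
Fix a color $j$ and let $X^1=(c^*)^{-1}(j)$. For $i=1,\dots,d$, apply Lemma~\ref{lem:sep} to $X^i$ to obtain $S^i$ and $F^i$, and set $X^{i+1}=X^i\setminus S^i$. Make the vertices of $S^1,\dots,S^d$ pins of color $j$, and let $F_j=F^1\cup\dots\cup F^d$. Do this for every color.

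A vertex of $X^1$ that is not a pin lies in every $X^i$, and hence not in $F_j$. So $c^*$ obeys the frame. Now let $uv$ cross $A$, with $u\notin F_j$. Then $v$ has a neighbor in each of the disjoint sets $S^1,\dots,S^d$, so it is $j$-saturated. Thus no dependence crosses $A$.
\end{proof}

Let $\Phi$ be the family of all frames with at most $3qds$ pins in which each $F_j$ is a union of at most $3d$ threshold sets. It contains the union of any three frames from Lemma~\ref{lem:frame}, and it can be enumerated in time $n^{O(s)}$.

\subsection{Connectivity and acyclicity}

In this section, a \emph{key} consists of a frame from $\Phi$, a set $H\supseteq P$ of at most $2^{q+2}(|P|+1)$ \emph{hubs}, and a coloring of $H$ that extends that of the pins. The blocks of a key are those of its frame. An edge of $G$ is \emph{live} if its ends lie in the same block or one of them is a hub. For $J\subseteq[q]$, let $H_J$ and $P_J$ be the sets of hubs and of pins with a color in $J$.

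\begin{definition}
Let $c$ be a coloring of a union $U$ of blocks. For $J\in\mathcal C\cup\mathcal A$, let $\Gamma_J(c)$ be the graph on $c^{-1}(J)\cup H_J$ formed by the live edges that have at least one end outside $H$. We call $c$ \emph{admissible} if
\begin{enumerate}
\item $c$ obeys the frame and gives the hubs in $U$ their colors,
\item for $J\in\mathcal A$, no vertex of $c^{-1}(J)\setminus H$ has two neighbors in $P_J$,
\item for $J\in\mathcal A$, the graph $\Gamma_J(c)$ is a forest, and
\item for $J\in\mathcal C$, every component of $\Gamma_J(c)$ contains a hub.
\end{enumerate}
The \emph{type} of an admissible coloring consists of the sizes of its color classes and, for each $J\in\mathcal C\cup\mathcal A$, the partition of $H_J$ given by the components of $\Gamma_J(c)$.
\end{definition}

There are $n^{O(s)}$ keys, and each has $n^{O(s)}$ types.

\begin{lemma}\label{lem:types}
Let $c_1,c_2$ be colorings of disjoint unions of blocks. If $c_1\cup c_2$ is admissible, then so are $c_1$ and $c_2$. If $c_1$ and $c_2$ are admissible, then their types determine whether $c_1\cup c_2$ is admissible and, if so, its type.
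\end{lemma}
\begin{proof}
Conditions 1 and 2 concern single vertices, and the sizes add up. Assume that condition~1 holds. Then $\Gamma_J(c_1\cup c_2)$ is the union of $\Gamma_J(c_1)$ and $\Gamma_J(c_2)$. These graphs have no common edge, and their common vertices are $H_J$. So the components of the union that contain no hub are exactly those of the two parts. The partition of $H_J$ in the union is the join $\pi_1\vee\pi_2$ of the two partitions. If both parts are forests, then counting edges shows that their union is a forest if and only if $|\pi_1|+|\pi_2|=|H_J|+|\pi_1\vee\pi_2|$.
\end{proof}

Call a key \emph{good} if $c^*$ is admissible and, for every $J\in\mathcal C$, the live edges within $(c^*)^{-1}(J)$ connect this set.

\begin{lemma}\label{lem:good}
Every frame of $\Phi$ that is obeyed by $c^*$ extends to a good key.
\end{lemma}
\begin{proof}
Write $X_J=(c^*)^{-1}(J)$. Start with $H=P$, and color all hubs as in $c^*$. For each $J\in\mathcal A$, add the vertices of $X_J\setminus P$ that have two or more neighbors in $P_J$. By Lemma~\ref{lem:forest} there are at most $|P|$ of them.

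Let $J\in\mathcal C$ with $X_J\ne\emptyset$. Add one vertex of $X_J$ to $H$. Let $\Gamma$ be the spanning subgraph of $G[X_J]$ formed by the edges that lie in a block or contain a pin. By $(\ast)$, both ends of any other edge of $G[X_J]$ are adjacent to $P_J$. Since $G[X_J]$ is connected, it follows that either $\Gamma$ is connected or each of its components contains a pin. So at most $|P|$ edges of $G[X_J]$ suffice to connect $\Gamma$. Add their ends to $H$, which makes them live.

In total, $|H|\le|P|+2^q|P|+2^q(2|P|+1)\le2^{q+2}(|P|+1)$. Conditions 1 to 3 hold for $c^*$. For $J\in\mathcal C$, the live edges connect $X_J$, and $X_J$ is empty or contains a hub. Removing the edges between hubs leaves a hub in every component, which is condition~4.
\end{proof}

\begin{lemma}\label{lem:exchange}
Fix a good key and a union $U$ of its blocks. Let $c$ be an admissible coloring of $U$ that has the same type as $c^*|_U$ and satisfies $\cost(c)\le\cost(c^*|_U)$. Then $c=c^*|_U$.
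\end{lemma}
\begin{proof}
Let $c'=c\cup c^*|_{\overline U}$. By Lemma~\ref{lem:types}, $c'$ is admissible and has the same type as $c^*$. Its cost is at most that of $c^*$. Since the optimum is unique, it suffices to show that $c'$ is feasible. Its color classes have the same sizes as those of $c^*$.

For each $J\in\mathcal C\cup\mathcal A$, the live edges within $(c')^{-1}(J)$ form the graph $\Gamma_J(c')\cup G[H_J]$. Let $J\in\mathcal C$. By condition~4, the partition of $H_J$ determines whether this graph is connected. Thus it is connected or empty, as it is for $c^*$.

Let $J\in\mathcal A$. By the count in the proof of Lemma~\ref{lem:types}, the partition of $H_J$ determines whether this graph is a forest. Thus it is a forest, as it is for $c^*$. It remains to see that every edge $uv$ within $(c')^{-1}(J)$ is live. Otherwise, $u$ and $v$ lie outside $H$ and in different blocks. By $(\ast)$, the vertex $v$ has $d\ge2$ neighbors in $P_J$, contrary to condition~2.
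\end{proof}

\subsection{Algorithm}

Let $\mathcal U$ consist of $V$ and of all blocks of all frames in $\Phi$. The pool now holds colorings of subsets of $V$.

\begin{algorithm}\label{alg:local}
Start with the pool of all colorings of single vertices. Perform $n$ rounds. In each round, do the following for every key and every $U\in\mathcal U$ that is a union of blocks $D_1,\dots,D_m$ of this key:
\begin{enumerate}
\item A \emph{candidate} for $D_i$ is an admissible coloring of $D_i$ that is the restriction of a coloring in the pool at the start of the round.
\item Let the table $T_0$ contain the empty coloring. For $i=1,\dots,m$, form all admissible unions of a member of $T_{i-1}$ with a candidate for $D_i$. Let $T_i$ keep a cheapest one of each type.
\item Add the members of $T_m$ to the pool.
\end{enumerate}
Finally, return the cheapest feasible coloring of $V$ in the pool, if there is one.
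\end{algorithm}

\begin{lemma}\label{lem:assemble}
If the key is good and $c^*|_{D_i}$ is a candidate for every $i$, then $c^*|_U\in T_m$.
\end{lemma}
\begin{proof}
Let $U_i=D_1\cup\dots\cup D_i$, and assume inductively that $c^*|_{U_{i-1}}\in T_{i-1}$. Then $c^*|_{U_i}$ is formed in step $i$, and it is admissible by Lemma~\ref{lem:types}. The coloring that is kept for its type costs no more. By Lemma~\ref{lem:exchange}, the two are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Fix a decomposition of width at most $w$. For every node $t$ other than the root, let $\beta_t$ be a frame that separates $V_t$, as given by Lemma~\ref{lem:frame}. The \emph{pieces} of $t$ are the blocks of $\beta_t$ contained in $V_t$. The only piece of the root is $V$. All pieces belong to $\mathcal U$.

We claim that after $h$ rounds the pool contains $c^*|_U$ for every piece $U$ of every node of height at most $h$. The only piece of a leaf is a single vertex, so this holds for $h=0$.

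Let $t$ have height $h\ge1$ and children $t_1,t_2$, and let $U$ be a piece of $t$. Let $\beta\in\Phi$ be the union of $\beta_{t_1}$, $\beta_{t_2}$ and, if $t$ is not the root, $\beta_t$. By Lemma~\ref{lem:good}, $\beta$ extends to a good key. The blocks of $\beta$ refine those of the frames that were united. Hence $U$ is a union of blocks of $\beta$, and each of these blocks $D$ lies within a piece of $t_1$ or of $t_2$. By induction and Lemma~\ref{lem:types}, $c^*|_D$ is a candidate in round $h$. By Lemma~\ref{lem:assemble}, this round adds $c^*|_U$ to the pool. This proves the claim. Applied to the root, it shows that the algorithm returns $c^*$.

The numbers of keys, of sets in $\mathcal U$ and of types are all $n^{O(s)}$. So each round adds $n^{O(s)}$ colorings to the pool, and the total running time is $n^{O(s)}=n^{O(w^2\log w)}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

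We have shown that \FVS, its connected variant and all local problems are polynomial-time solvable on graphs of bounded mim-width, although finding a decomposition of bounded width for these graphs is NP-hard. The existence of a decomposition is all that the algorithms use.

Three questions remain. First, can the exponent in Theorem~\ref{thm:local} be made linear in $w$, as it is in Theorem~\ref{thm:fvs}? Second, the algorithms of~\cite{BK} also count feedback vertex sets modulo $2$, whereas ours follow a single optimum. Is counting, for instance of independent sets, possible in XP time without a decomposition? Third, is there an XP algorithm that on every graph either returns an optimal solution or correctly reports that the mim-width exceeds $w$?

\end{document}
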